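# A Szemerédi–Trotter Theorem for Weighted Shortest Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coppersmith and Elkin showed that preserving the distances between $p$ pairs of nodes in an $n$-node weighted graph can require $\Omega(n^{2/3}p^{2/3}+n)$ edges. We prove that this bound is tight up to a factor $n^{o(1)}$, in directed and undirected graphs with arbitrary positive real weights. For $p=n$, the upper bound drops from $O(n^{3/2})$ to $n^{4/3+o(1)}$. For $p=\sqrt n$ in directed graphs, it drops from $O(n^{7/6})$ to $n^{1+o(1)}$.

The proof is a local-to-global argument. In an acyclic system of paths that is too dense, we splice many local reroutings into one that beats a shortest path. For general directed graphs, we use roundtrip distances to show that every system that is too dense contains an acyclic one that is still too dense.

## 1 Introduction

How many edges can $p$ unique shortest paths cover? Segments in the plane are unique shortest paths, and for them the Szemerédi–Trotter theorem [ST83] gives the answer: $n$ points and $p$ lines have $O(n^{2/3}p^{2/3}+n+p)$ incidences. The extremal point–line configurations yield the following lower bound for graphs.

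**Theorem 1.1** ([CE06]). *There are $n$-node weighted undirected graphs with $p$ node pairs such that every subgraph preserving the distances of these pairs has $\Omega(n^{2/3}p^{2/3}+n)$ edges.*

No denser weighted example has been found since, yet the upper bounds for arbitrary weights have stayed polynomially larger.

Our approach has parallels with the local-to-global theorems that Amiri and Wargalla [AW20] and Akmal and Wein [AW22] proved for routing with congestion. When shortest paths overlap heavily, the pigeonhole principle supplies other paths through the places one cares about, and their subpaths can be spliced into one global path. Akmal and Wein also showed that in directed graphs, where paths may visit the same places in different orders, the principle survives in *roundtrip* form. We too splice subpaths, and we share their roundtrip view of directed graphs, although we do not invoke their theorems.

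### 1.1 Structural Results

The question we address is:

> *Can shortest paths in a weighted graph be polynomially denser than lines in the plane?*

They cannot, even in directed graphs.

**Theorem 1.2.** *Let $G$ be an $n$-node directed or undirected graph with positive real weights. Let $P_1,\dots,P_p$ be distinct paths, each the unique shortest path between its endpoints. Their union has at most $n^{o(1)}\,(n^{2/3}p^{2/3}+n)$ edges.*

The $o(1)$ term depends only on $n$, and not on the weights.

### 1.2 Distance Preserver Problems

#### 1.2.1 Background

> **Pairwise Distance Preserver:** Given a graph $G$ and $p$ node pairs, find a sparse subgraph in which each pair has the same distance as in $G$.

The main previous upper bounds are as follows.

| Graphs | Number of edges | Source |
|---|---|---|
| weighted, directed | $O(\min\{n+n^{2/3}p,\ np^{1/2}\})$ | [CE06, Bod21] |
| weighted, undirected | $O(\min\{n+n^{1/2}p,\ np^{1/2}\})$ | [CE06] |
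| unweighted, directed | $\tilde O(n+n^{5/6}p^{2/3})$ | [HXX25] |
| unweighted, undirected | $O(n^{2/3}p^{2/3}+np^{1/3})$ | [BV21] |
| unweighted, undirected, $\sqrt n\le p\le n$ | $O(n^{8/9}p^{4/9})$ | [CCTY26] |

The weighted bounds use only *consistency*: two unique shortest paths cannot meet, separate and meet again. They are the best that consistency can give [BV21, BHT23]. Hoppenworth, Xu and Xu [HXX25, Open Question 1] asked whether exact preservers can beat consistency, and left the weighted case open.

#### 1.2.2 Results for Preservers

Breaking ties by a small perturbation of the weights, we obtain the following from Theorem 1.2.

**Corollary 1.3.** *Any $p$ pairs in an $n$-node directed or undirected graph with positive weights have a distance preserver with at most $n^{o(1)}(n^{2/3}p^{2/3}+n)$ edges.*

With Theorem 1.1, this determines the exponent of the weighted problem for every $p$. We do not remove the factor $n^{o(1)}$, so earlier bounds remain sharper where they already had the right exponent.

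In directed weighted graphs, $\Omega(n^{2/3}p^{2/3})$ edges can be necessary for any given finite stretch [HXX25]. So in that setting exactness costs no polynomial factor over approximation, which answers the second half of [HXX25, Open Question 2].

Bodwin, Hoppenworth and Trabelsi [BHT23] studied the extremal size $\mathrm{RP}^*(n,p)$ of online reachability preservers. They proved that it is $\Omega(n^{2/3}p^{2/3}+n)$, and at most a constant times the extremal size of directed weighted distance preservers. This gives a further consequence.

**Corollary 1.4.** *In the model of [BHT23], $\mathrm{RP}^*(n,p)$ equals $n^{2/3}p^{2/3}+n$ up to a factor $n^{o(1)}$.*

### 1.3 Acyclic Structure in Directed Graphs

One step of the proof may be useful elsewhere. If directed shortest paths exceed the Szemerédi–Trotter bound by a polynomial factor, then an *acyclic* selection of their nodes does too (Lemma 2.4).

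The closest earlier result is the reduction from directed to acyclic graphs in [HXX25], which restricts attention to the nodes of one path. Even with an optimal acyclic bound, it gives only $O(n^{3/4}p^{3/4}+n^{1/2}p+n)$ for directed graphs. Our reduction preserves the exponents.

## 2 Preliminaries

We treat an undirected edge as two directed edges. After adding very heavy edges and perturbing the weights slightly, we may assume that $G$ is strongly connected and that all its shortest paths are unique. Neither change affects $P_1,\dots,P_p$. Note that $p\le n^2$.

For a node $v$ on a path $P$, let $x_P(v)$ be the distance to $v$ from the first node of $P$. The *roundtrip distance* $r(u,v)=\mathrm{dist}(u,v)+\mathrm{dist}(v,u)$ is a metric, and all diameters refer to it.

Logarithms are base 2. We fix $\varepsilon\in(0,1)$ and take $n$ large. Hidden constants may depend on $\varepsilon$.

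### 2.1 Marks and Systems

Assign each edge $(u,v)$ of $P_1\cup\dots\cup P_p$ to one path $P$ containing it, and call $(P,v)$ a *mark*. Marks are in bijection with edges, and two paths with marks at $v$ enter $v$ along different edges.

A *system* is any set $S$ of marks. It involves $n_S$ nodes and $p_S$ paths. It is *acyclic* if the nodes have a linear order in which the marks of every path appear in increasing order. A nonempty system is *$\varepsilon$-dense* if
$$|S|\ge n^{\varepsilon}\max\{n_S,\ p_S,\ (n_Sp_S)^{2/3}\}.$$

**Observation 2.1.**

1. If every path of $S$ has at least $\ell\ge2$ marks, then $\binom{\ell}{2}p_S\le n_S^2$.
2. If $z$ lies on the shortest path from $u$ to $v$, then $r(u,z)\le r(u,v)$ and $r(z,v)\le r(u,v)$.

*Proof.* Two paths with marks at $u$ and then at $v$ would share the subpath between them, and so enter $v$ along the same edge. This proves (1). For (2), use $\mathrm{dist}(z,u)\le \mathrm{dist}(z,v)+\mathrm{dist}(v,u)$ and its mirror image. ∎

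### 2.2 Splicing Subpaths

A *switch* from $P$ to $Q$ is an ordered pair of marks $(P,u),(Q,v)$. Its *cost* is $x_P(u)-x_Q(v)$, so reversing a switch negates its cost. A *transfer* is a switch with $u=v$ and $P\ne Q$.

**Lemma 2.2** (Splicing). *Consider switches $(Q_i,u_i),(Q_{i+1},v_i)$ for $1\le i\le m$, where $Q_{m+1}=Q_1$. Suppose that $v_i$ strictly precedes $u_{i+1}$ on $Q_{i+1}$ for all $i<m$. Then their total cost is at least $-\sum_i\mathrm{dist}(u_i,v_i)$. If all are transfers, their total cost is positive.*

*Proof.* Follow $Q_1$ from its first node to $u_1$, take the shortest path to $v_1$, follow $Q_2$ to $u_2$, and so on until $v_m$. The length of this walk is $x_{Q_1}(v_m)$ plus the total cost plus $\sum_i\mathrm{dist}(u_i,v_i)$. It is at least $x_{Q_1}(v_m)$.

If all switches are transfers, then $m\ge2$ and the walk enters $v_m$ along the edge of $Q_m\neq Q_1$. It therefore differs from the unique shortest path and is strictly longer. ∎

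### 2.3 From Systems to the Main Theorem

**Lemma 2.3** (Acyclic Result). *For large $n$, no acyclic system is $\varepsilon$-dense.*

**Lemma 2.4** (Directed Result). *For large $n$, every $\varepsilon$-dense system contains an acyclic $(\varepsilon/3)$-dense system.*

Together these show that, for every $\varepsilon$ and all large $n$, there are fewer than $n^\varepsilon\max\{n,p,(np)^{2/3}\}$ marks. Since $p\le(np)^{2/3}$, Theorem 1.2 follows.

### 2.4 Organization

Section 3 is an informal overview. Section 4 proves Lemma 2.3 and Section 5 proves Lemma 2.4. The two proofs are independent, and each has its own parameters.

## 3 Technical Overview

### 3.1 Prior Work

Suppose each path has $\ell$ marks and each node has $d$. The desired bound reads $p\ge\ell d^2$, up to lower-order factors. Consistency gives this for $\ell=2$. What must be shown is that the number of paths in a cluster grows linearly with the length of the cluster.

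Chen, Chen, Tan and Yang [CCTY26] prove such growth for balls of radius at most $d$, when the paths are edge-disjoint and the graph is unweighted and undirected. Their argument relies on distances being small integers.

### 3.2 Acyclic Systems

Suppose the growth is sublinear. Then two paths in a common small cluster typically share many other clusters.

Within one cluster, we find a cyclic sequence of paths, with a route from each to the next, whose total cost is nonpositive. This is not yet a contradiction, since the routes overlap in the acyclic order and cannot be concatenated. However, a typical route has a substitute, no more expensive, in an earlier or later cluster. The substitute can be joined to a neighboring route. Repeating this leaves one closed route, contrary to Lemma 2.2.

Substitutes are chosen only by comparing costs, which is why the size of the weights plays no role.

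### 3.3 Roundtrips in Directed Graphs

**Challenge 1: Paths may share clusters in opposite orders.** This resembles the reversing behavior studied in [AW22], and it makes the cheaper substitute useless. We instead take the paths through one small roundtrip ball. Distance from its center orders them all, up to the scale of the ball.

**Challenge 2: We can afford this selection only once.** Repeating it at every scale would destroy the density. But once the coarse clusters are ordered, pairs of paths meet again in a known order. Splicing then forces their distances to agree, which orders the next scale at little cost.

## 4 Acyclic Systems

All systems in this section respect one fixed acyclic order. Set
$$\omega=\log\log n,\quad \Lambda=\log^7n,\quad M=\lceil2^{\omega^2}\rceil,\quad \rho=2^{\omega^3},\quad k=\lceil\omega^{12}\rceil .$$

A *journey* from $P$ to $Q$ is a nonempty sequence of transfers at strictly increasing nodes, leading from $P$ to $Q$, in which each transfer starts on the path where the previous one ended. A *loop* of length $m$ is a cyclic sequence of $m$ distinct paths, with a journey from each to the next, whose total cost is at most 0. By Lemma 2.2, there is no loop of length 1.

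**Definition 4.1.** An *$(\ell,d)$-block* is a nonempty system $B$ in which each path has exactly $\ell$ marks and $|B|\ge d\,n_B$. A *knot* in $B$ is a nonempty $T\subseteq B$ with
$$p_T\le p_B/\rho,\qquad |T|\ge(\ell/\Lambda)\,p_T,\qquad |T|\ge (d/\Lambda)\,n_T .$$
The block is *robust* if the marks of some set of at least $p_B/2$ paths contain no knot.

### 4.1 Local Loop Lemma

For a symmetric stochastic matrix $K$, let $K(Y,Y^c)$ be the sum of its entries from a set $Y$ to the complement. We use two standard forms of Cheeger's inequality [SJ89, GMT06].

- If $g\ge0$ and $K(Y,Y^c)\ge\eta|Y|$ for every subset $Y$ of the support of $g$, then $\langle g,(I-K)g\rangle\ge\frac{\eta^2}{2}\|g\|_2^2$.
- If $K(Y,Y^c)\ge\eta|Y|$ for every $Y$ with at most half of the states, then the second eigenvalue of $K$ is at most $1-\eta^2/2$.

**Lemma 4.2** (Local Loop Lemma). *A robust $(\ell,d)$-block $B$ with $\ell\ge M$ and $d\ge\rho^{30}$ contains at least $p_B^2/\rho^{21}$ loops of length $k$, any two of which share at most one path of their cyclic sequences.*

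*Proof.* Write $q=p_B\ge d$, $b=q/\rho$ and $\phi=1/(16\log\rho)$. Let $F$ be any graph on the paths with at most $q^2/\rho^{20}$ edges. We find a loop of length $k$ whose paths are independent in $F$. The lemma then follows greedily, with $F$ recording the pairs already used.

Steps 1–3 adapt known techniques: expander extraction [KS96], expander pruning [SW19], and mixing from the expansion of small sets [GMT06].

**Step 1: An expander.** For a system $T$, let $\mu(T)=\ell p_T+dn_T$ and $\delta(T)=|T|/\mu(T)$. Start with the knot-free system given by robustness, which has $\delta\ge1/4$ and $\mu\le2q\ell$. While possible, pass to a nonempty subsystem that either increases $\delta$, or at least halves $\mu$ while decreasing $\delta$ by at most $\phi$.

A subsystem with $\delta\ge1/8$ has more than $b$ paths, since it is not a knot. So it has $\mu>q\ell/\rho$. Hence there are at most $\log(2\rho)$ halving steps, and the final system $T$ has $\delta=\delta(T)\ge1/8$ and $p_T>b$. Each path has at least $\ell/8$ marks in $T$, as otherwise deleting it would increase $\delta$.

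Give paths weight $\ell$ and nodes weight $d$, and split the paths and nodes of $T$ into two sides of weights $\mu_1\le\mu_2$. The sides contain at most $(\delta-\phi)\mu_1$ and $\delta\mu_2$ marks. So at least $\phi\mu_1$ marks have their path and node on different sides.

For a system $R$ with at most $s$ marks per path, define a Markov chain $K[R,s]$ on its paths. It performs each available transfer at a node $v$ with probability $1/(s\deg_R v)$, where $\deg_Rv$ counts the marks at $v$. Otherwise it stays put, at cost 0. Transfers and stays of positive probability are called *moves*.

A transfer and its reverse are equally likely. The transition matrix is $\frac1s\sum_v\mathbf 1_v\mathbf 1_v^{\top}/\deg_Rv$ plus a nonnegative diagonal, where $\mathbf 1_v$ indicates the paths marked at $v$. So it is symmetric and positive semidefinite. These properties survive if we *suppress* a transfer and its reverse by turning them into stays.

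Let $K=K[T,\ell]$. Given a set $Y$ of paths, put each node on the side holding the majority of its marks. A node with $a$ marks on one side and $a'$ on the other contributes $aa'/(\ell(a+a'))\ge\min(a,a')/(2\ell)$ to $K(Y,Y^c)$. Therefore
$$K(Y,Y^c)\ge\tfrac\phi2\min(|Y|,|Y^c|).\tag{1}$$

**Step 2: Reserving layers.** Let $J=\lceil256\log n\rceil$ and $s=\lfloor\ell/\log^3n\rfloor$. Reserve the last $2Js$ marks of each path in $T$, and cut them into $2J$ consecutive segments of $s$ marks. Let $R_a$ consist of the $a$-th segments of all paths.

Obtain $K'$ from $K$ by suppressing all transfers that involve a reserved mark. Their probabilities sum to $O(p_T/\log^2n)$.

Remove the at most $2q/\rho^5$ paths whose degree in $F$ exceeds $q/\rho^{15}$. Then apply the following rules exhaustively. Removing a path also removes its marks.

1. If a node has fewer than $d/\log^6n$ marks in some $R_a$, delete those marks.
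2. If a path has fewer than $s/2$ marks in some $R_a$, remove it.
3. If a set $Y$ of at most half of the remaining paths has $K'$-entries summing to less than $\phi|Y|/10$ toward the other remaining paths, remove $Y$.

Since $dn_T\le8\ell p_T$, Rule 1 deletes $O(\ell p_T/\log^5n)$ marks. So Rule 2 removes $O(p_T/\log^2n)$ paths. At every moment, the set $X$ of removed paths therefore satisfies
$$K(X,X^c)\le O(p_T/\log^2 n)+\phi|X|/10 .$$
By (1), $|X|\le\frac23p_T$ implies $|X|=o(p_T)$. No single step can take $|X|$ from $o(p_T)$ to above $\frac23p_T$. So a nonempty set $\Omega$ of paths remains.

Let $K_0$ be $K'$ on $\Omega$, with transfers leaving $\Omega$ suppressed. Its second eigenvalue is at most $1-\phi^2/200$. For $1\le a\le2J$, let $K_a=K[R_a,s]$.

A *sweep* applies $K_0,K_1,\dots,K_{2J}$ in turn. Consecutive transfers in a sweep use an earlier and then a later mark of the same path. Hence a sweep with distinct endpoints gives a journey.

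**Step 3: Sweeps mix.** We claim that $K_a(Y,Y^c)\ge|Y|/8$ whenever $a\ge1$ and $|Y|\le b$. The set $Y$ has at least $s|Y|/2$ marks in $R_a$. Each mark at a node where $Y$ is in the minority contributes at least $1/(2s)$. If the claim failed, at least $s|Y|/4$ marks would lie at nodes where $Y$ holds at least half of the marks, and hence at least $d/(2\log^6n)$ of them. These would form a knot.

Let $f$ be a probability vector and $g=\max(f-1/b,0)$. The support of $g$ has size at most $b$, and $\|g\|_2^2\ge\|f\|_2^2-2/b$. Since $0\preceq K_a\preceq I$,
$$\|f\|_2^2-\|K_af\|_2^2\ \ge\ \langle f,(I-K_a)f\rangle\ \ge\ \langle g,(I-K_a)g\rangle\ \ge\ \tfrac1{128}\big(\|f\|_2^2-2/b\big).$$
Thus any $J$ of the chains $K_1,\dots,K_{2J}$, applied in succession, take any distribution to one with
$$\|f\|_2^2\le3/b.\tag{2}$$

It follows that the rows and columns of the sweep matrix $\Pi=K_0K_1\cdots K_{2J}$ have squared norm at most $3/b$. Splitting the product in the middle shows that its entries are at most $3/b\le3\rho/|\Omega|$. Moreover, for $m\ge k/3$,
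$$\big|\,|\Omega|\,\Pi^m(P,Q)-1\big|\le3\rho\,(1-\phi^2/200)^{m-2}\le\rho^{-2}.\tag{3}$$
This estimate persists when further steps are added at either end.

**Step 4: Most tours avoid $F$.** A *tour* is a sequence of $k$ sweeps that returns to its starting path. It has $N=k(2J+1)\le\log^2n$ moves $e_t$, where $e_t$ goes from state $u_t$ to state $u_{t+1}$ and $t\in\mathbb Z_N$. We regard moves and states as labeled by their time $t$.

The weight $w(W)$ of a tour $W$ is the product of the probabilities of its moves. Its *corners* are the $k$ paths at which sweeps begin. It is *valid* if its corners are distinct and independent in $F$. We need a valid tour of nonpositive cost.

Let $\pi(e)$ be the probability of the move $e$ divided by $|\Omega|$. This is the probability of seeing $e$ in the *stationary chain*, which starts uniformly and need not return. We claim that
$$\text{the invalid tours containing $e$ have total weight at most }\rho^{-2}\pi(e).\tag{4}$$

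Omit one sweep not containing $e$, and bound its contribution by $3\rho/|\Omega|$. The weight in (4) is then at most $3\rho\,\pi(e)$ times the probability, given $e$, that the $k$ corners of $k-1$ stationary sweeps are invalid.

Between any two corners lie $J$ consecutive steps from $K_1,\dots,K_{2J}$ that do not include $e$. By reversing time if necessary, assume they come after $e$. Condition on everything before them. The later corner then satisfies (2). By Cauchy–Schwarz, it equals or is adjacent to the earlier corner with probability at most $\sqrt{(3/b)(2q/\rho^{15})}\le3\rho^{-7}$. A union bound over pairs of corners gives (4).

**Step 5: Exact cancellation.** Transfers cancel their reverses, so $\sum_e\pi(e)\,\mathrm{cost}(e)=0$. It suffices to give the valid tours positive weights so that each move $e$ receives total weight *exactly* $\pi(e)$. Approximate equality would not do, because costs are unbounded. As in work on fractional graph decompositions [BKLMO17], we correct an approximate solution.

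A *circulation* $z$ is a real function on moves with equal inflow and outflow at every state. Let $\hat z(e)=z(e)/\pi(e)$ and $\|z\|=\max_e|\hat z(e)|$. Let $\hat z(u)$ be $|\Omega|$ times the flow through the state $u$. In the stationary chain, this is the mean of $\hat z$ over the moves leaving $u$, and also over the moves entering $u$. Let $\bar z$ be the total flow at any one time, which is the mean of $\hat z(u)$. Define
$$c_z(W)=\bar z+\sum_t\hat z(e_t)-\sum_t\hat z(u_t),\qquad (\Phi z)(e)=\sum_{W\ni e,\ W\text{ valid}}w(W)\,c_z(W).$$
Then $\Phi$ is a linear map from circulations to circulations. Also $|c_z|\le(2N+1)\|z\|$ and $c_\pi=1$. We claim that
$$\|\Phi z-z\|=O(N/\rho^2)\,\|z\|.\tag{5}$$

Fix a move $e$, and relabel time so that $e=e_0$. By (4), we may include the invalid tours in the sum. With $a=\lfloor N/2\rfloor+1$, write
$$c_z(W)=\hat z(e)+[\bar z-\hat z(u_a)]+\sum_{t=1}^{a-1}[\hat z(e_t)-\hat z(u_t)]+\sum_{t=a}^{N-1}[\hat z(e_t)-\hat z(u_{t+1})].$$
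Each term is determined by a run of at most $N/2+2$ consecutive moves that includes $e$. By (3), the tours containing a given such run have total weight $1\pm\rho^{-2}$ times its stationary probability.

In the stationary chain given $e$, every bracket in the two sums has mean 0. By (3), the first bracket has mean $O(\rho^{-2})\|z\|$. The remaining term contributes $\pi(e)\hat z(e)=z(e)$. This proves (5).

By (5), $\Phi$ is invertible, and $z=\Phi^{-1}\pi$ satisfies $\|z-\pi\|=O(N/\rho^2)$. Hence $c_z(W)=1\pm O(N^2/\rho^2)>0$. The weights $w(W)c_z(W)$ are as required, so some valid tour has nonpositive cost. ∎

### 4.2 A Hierarchy of Blocks

Two systems are *separated* if all nodes of one precede all nodes of the other.

**Lemma 4.3.** *Let $B$ be an $(\ell,d)$-block, where $\ell/M\ge2$ is an integer. Then $B$ contains disjoint $(\ell/M,\,d/\Lambda^3)$-blocks, called its children, with at least $|B|/\Lambda^2$ marks in total. Children that share a path are separated. If $B$ is not robust, each child has at most $p_B/\rho$ paths.*

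*Proof.* If $B$ is robust, let $\mathcal T=\{B\}$. Otherwise let $\mathcal T$ be a maximal family of knots with disjoint sets of paths. Such a family covers more than half of the paths.

In both cases, $\sum_{T\in\mathcal T}|T|\ge|B|/(2\Lambda)$ and $\sum_{T\in\mathcal T}n_T\le\Lambda|B|/d$. Keep only these marks, and discard paths with fewer than $\ell/M$ of them. At least $|B|/(4\Lambda)$ marks remain.

Halve the ordered node set recursively, giving intervals at no more than $2\log n$ depths. An interval is *heavy* for a path if it holds at least $\ell/M$ of its marks. Each mark lies in a non-heavy half of a heavy interval. So a path with $m$ marks has at least $mM/(2\ell)$ heavy intervals.

Choose the depth with the most pairs of a path and a heavy interval, and keep exactly $\ell/M$ marks from each such pair. This keeps at least $|B|/(16\Lambda\log n)$ marks. Group them by their member of $\mathcal T$ and their interval.

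Discard the groups averaging fewer than $d/\Lambda^3$ marks per node, which loses at most $|B|/\Lambda^2$ marks. The remaining groups are the children. ∎

### 4.3 Proof of Lemma 2.3

Suppose $S$ is acyclic and $\varepsilon$-dense. Discard the paths with only one mark. Trim each other path to $2M^h$ marks with $h$ as large as possible, and keep the value of $h$ that retains the most marks.

This loses a factor $n^{o(1)}$. We obtain an $(\ell_0,d_0)$-block $B_0$, with $\ell_0=2M^h$ and $d_0=|B_0|/n_{B_0}$, such that
$$\ell_0,\ d_0\ge n^{\varepsilon/2},\qquad \ell_0d_0^2\ge n^{\varepsilon}p_{B_0}.$$
In particular $h=\Theta(\log n/\omega^2)$.

Apply Lemma 4.3 recursively for $h$ levels. Level $i$ consists of $(\ell_0/M^i,\,d_0/\Lambda^{3i})$-blocks, and $\Lambda^{3h}=n^{o(1)}$. Blocks on the same level that share a path are separated.

**Finding a level with slow growth.** Choose a random chain $B_0\supseteq B_1\supseteq\dots\supseteq B_h$, picking each child with probability proportional to its number of marks. Write $\Pr(B)$ for the probability that the chain contains $B$.

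Call a block $B$ on level $i$ a *cell* if it is robust, $\varepsilon h/10\le i<h$, and for every $j\le i$ its ancestor $A$ that is $j$ levels up satisfies
$$p_A\le M^{(1-\varepsilon/4)j}\,p_B.\tag{6}$$

Every chain contains a cell. To see this, note that $p_{B_h}\le n_{B_h}^2$ by Observation 2.1, and $2p_{B_h}\ge d_0\Lambda^{-3h}n_{B_h}$. So $p_{B_h}\ge d_0^2n^{-o(1)}$, and $p_{B_0}/p_{B_h}\le M^{(1-\varepsilon/2)h}$.

The sequence $\log_Mp_{B_i}+(1-\varepsilon/4)i$ therefore rises by at least $\varepsilon h/4$ overall, and by at most 1 per step. It reaches a new maximum at least $\varepsilon h/4$ times, and (6) holds at each such index. (This is the argument of Pliss's lemma.) At most $\log(n^2)/\log\rho=o(h)$ of $B_0,\dots,B_{h-1}$ are not robust, so one of these indices gives a cell.

Fix a level whose cells have total probability at least $1/h$. In each cell $B$ on this level, take the loops from Lemma 4.2 and give each the weight $\Pr(B)/p_B^2$. The total weight is at least $1/(h\rho^{21})$.

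If $A$ is $j$ levels above $B$, then $\Pr(B)\le\Pr(A)\,\Lambda^{2j}|B|/|A|$. By (6), each loop from $B$ has weight at most
$$\Pr(A)\,\frac{\Lambda^{2j}}{M^j\,p_Ap_B}\ \le\ \Pr(A)\,\frac{M^{-\varepsilon j/5}}{p_A^2}.\tag{7}$$

**Shortening the loops.** We proceed in rounds, maintaining a parameter $j$ that starts at $\lceil\omega^2\rceil$. The invariant is that each surviving loop has a subset of its original paths as its cyclic sequence, and its journeys lie in the block $j$ levels above its cell.

Let $j'=\lceil10/\varepsilon\rceil j$. Consider a block $A$ that is $j'$ levels above the cells, and an ordered pair $P\ne Q$ of its paths. Among the journeys from $P$ to $Q$ in the loops under $A$, if there are any, choose a cheapest one. It lies in a block $A^*$ that is $j$ levels above the cells. Once all these choices are made, discard every loop under $A^*$ that has a journey from $P$ to $Q$.

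At most $M^j$ cells under $A^*$ contain $P$, and each has at most one loop through both $P$ and $Q$. So at most $p_A^2M^j$ loops under $A$ are discarded. By (7), the round discards total weight at most $M^{j-\varepsilon j'/5}\le M^{-j}$.

In a surviving loop, every journey now has a *substitute* with the same end paths and no greater cost. The substitute's block shares a path with the loop's block, so the two are separated. An earlier substitute can be concatenated with the next journey of the loop. A later substitute can be concatenated with the previous one.

Thus each journey forms a mergeable pair with a neighbor. In a loop of length $m\ge2$, a maximal set of disjoint mergeable pairs has size at least $m/4$. Merge these pairs. The new loop has length at most $3m/4$ and satisfies the invariant for $j'$.

After $O(\log k)=O(\log\omega)$ rounds, any surviving loop must have reached length 1. Throughout, $j=\omega^{O(1)}\le\varepsilon h/10$, so the required ancestors exist. The discarded weight is $O(\log\omega)\,2^{-\omega^4}$, which is less than $1/(h\rho^{21})$. So some loop reaches length 1, contradicting Lemma 2.2. ∎

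## 5 Directed Graphs

In this section, set
$$h=\lceil100/\varepsilon^2\rceil,\qquad M=n^{1/h},\qquad t=10h^2 .$$
The symbols $\lesssim$, $\gtrsim$ and $\approx$ hide factors $\log^{O(1)}n$.

A system is *ordered* on a family of disjoint node sets if the sets have a linear order along which the marks of each path never go backward.

### 5.1 Roundtrip Splitting Lemma

We will split a node set into *parts* $Y$, each with a *scale* $\lambda(Y)>0$. We write $\lambda(v)=\lambda(Y)$ for $v\in Y$.

**Definition 5.1.** A system is *aligned* if there are reals $\gamma(P)$ and $g(Y)$ such that every mark $(P,v)$ with $v\in Y$ satisfies
$$|\gamma(P)+x_P(v)-g(Y)|\le\lambda(Y)\log n .$$

**Lemma 5.2** (Roundtrip Splitting Lemma). *Let $S$ be a system on a set $A$ of at least two nodes. There are a subsystem $S'$ with $|S'|\gtrsim|S|$, and a partition of its nodes into parts with scales, such that:*

1. *Each part $Y$ has $|Y|\le\max(1,|A|/M)$ and $\operatorname{diam}Y<\lambda(Y)\le\operatorname{diam}A$.*
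2. *Each part $Y$ has a node of $A$, called its hub, within roundtrip distance $5\lambda(Y)$ of all its nodes. There are at most $M$ distinct hubs.*
3. *Every aligned $T\subseteq S'$ has a subsystem of size at least $|T|/2$ that is ordered on the parts.*

*Proof.* For $v\in A$, let $\sigma(v)$ be the least radius at which the closed roundtrip ball around $v$ contains more than $\max(1,|A|/M)$ nodes of $A$. Then $|\sigma(u)-\sigma(v)|\le r(u,v)$. Let $\lambda(v)$ be $\sigma(v)$ rounded down to a power of 2.

Greedily choose balls that are disjoint within $A$, in increasing order of radius. This gives at most $M$ centers, and each $v$ is within $2\sigma(v)\le4\lambda(v)$ of one. We now thin $S$ in four steps, each losing at most a polylogarithmic factor.

**(a) Separating the scales.** Keep the most popular residue of $\log\lambda(v)$ modulo $\lceil3\log n\rceil$. Distinct scales now differ by a factor of at least $n^3$.

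**(b) Forming the parts.** Let $\Gamma=\log^3n$. For each scale $\lambda$, we delete nodes carrying at most half of the marks of that scale. We arrange the other nodes in a list of parts of diameter less than $\lambda$, such that $\mathrm{dist}(u,v)\ge\lambda/\Gamma$ whenever $u$ is in a later part than $v$. The method is directed ball growing [Sey95, LR99].

Weigh each node by its number of marks, and let $X$ be the current set of nodes. If all distances within $X$ are below $\lambda/2$, make $X$ a part. Otherwise take $u,v\in X$ with $\mathrm{dist}(u,v)\ge\lambda/2$. The open out-ball of $u$ and the open in-ball of $v$, of radius $\lambda/4$, are disjoint. So one holds at most half of the weight of $X$.

Suppose it is the out-ball, and let $X_i=\{y\in X:\mathrm{dist}(u,y)\le i\lambda/\Gamma\}$. The total weight is at most $n^2$. So for some $i<\Gamma/4-1$, the shell $X_{i+1}\setminus X_i$ has at most $1/(4\log n)$ times the weight of $X_i$. Delete the shell, recurse on both sides, and list the parts of $X_i$ last. For an in-ball, argue symmetrically and list its parts first.

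Charge each shell to its ball $X_i$. Each node is charged at most $2\log n$ times, so at most half of the weight is deleted.

Property 1 now follows from the definition of $\sigma$. For Property 2, give each part the center assigned to one of its nodes.

**(c) Separating the positions.** Keep the most popular residue of $\lfloor\Gamma x_P(v)/\lambda(v)\rfloor$ modulo $\lceil5\Gamma\log n\rceil$. Along a path, two marks of scale $\lambda$ are now at distance less than $\lambda/\Gamma$ or more than $4\lambda\log n$.

**(d) Controlling changes of scale.** For a mark at $v$ on a given path, consider the maximal run of consecutive marks around it whose scales are at most $\lambda(v)$. Let $a_v$ and $b_v$ count the marks of this run before and after $v$.

Suppose that at least half of all marks have $a_v\ge b_v$. Among them, keep the most popular value of $\lfloor\log(b_v+1)\rfloor$. We claim that, for kept marks on one path,
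$$u\text{ precedes }v\ \text{ and }\ \lambda(u)>\lambda(v)\quad\Longrightarrow\quad r(u,v)\ge(n^3-2)\lambda(u).\tag{8}$$
If $v$ were in the run of $u$, then $b_u+1\ge a_v+b_v+2\ge2(b_v+1)$, which is impossible. So some $z$ between $u$ and $v$ has $\lambda(z)\ge n^3\lambda(u)$. By Observation 2.1, $r(u,v)\ge r(u,z)\ge\sigma(z)-\sigma(u)$, which gives (8).

If instead most marks have $b_v\ge a_v$, the symmetric choice gives (8) with "follows" in place of "precedes". Let $S'$ be the resulting system.

**Proof of Property 3.** Let $T\subseteq S'$ be aligned. Give each part the index $\lfloor g(Y)/(2\lambda(Y)\log n)\rfloor$, and keep the marks whose index has the more popular parity.

If the result is not ordered, there is a cycle of distinct parts $Y_1,\dots,Y_m$ such that, for each $i$, some path has a kept mark at $u_i\in Y_i$ and a later one at $v_i\in Y_{i+1}$. Let $\lambda$ be the largest scale on this cycle. Alignment gives
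$$0<\mathrm{dist}(u_i,v_i)\le g(Y_{i+1})-g(Y_i)+2\lambda\log n.\tag{9}$$

Sum (9) around the cycle, and connect $v_i$ to $u_{i+1}$ using the diameter bound. All these nodes then lie on a closed walk of length at most $3n\lambda\log n$. If the cycle had two scales, it would both enter and leave scale $\lambda$, contradicting (8) or its symmetric version. So all its parts have scale $\lambda$.

By (9), the index drops by at most 1 at each step. By parity it never drops, so it is constant. Then (9) gives $\mathrm{dist}(u_i,v_i)\le4\lambda\log n$, and (c) improves this to $\mathrm{dist}(u_i,v_i)<\lambda/\Gamma$. Every step of the cycle therefore goes forward in the list from (b), a contradiction. ∎

### 5.2 Ordering the First Levels

Let $S$ be $\varepsilon$-dense. The whole node set is the *window* of level 0. Apply Lemma 5.2 to each window of level $j$, and take its parts as the windows of level $j+1$. A singleton is its own only part. At level $h$, all windows are singletons.

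Let $\lambda_j(v)$ be the scale that $v$ receives when its level-$j$ window is split. By Property 1, it decreases with $j$.

Consider the $2(h+1)$ partitions of the surviving marks by window and by (path, window) pair, one of each kind per level. We make them uniform as follows.

1. Classify marks by the sizes of all their classes, rounded to powers of 2, and keep the most popular type. This keeps a fraction $\alpha\approx1$ of the marks.
2. Repeatedly delete any class that retains less than an $\alpha/(4h+4)$ fraction of its original size. This deletes at most half of the kept marks.

Call the result $S$ again. Let $I_j$ be the largest number of marks in a level-$j$ window, and $\ell_j$ the largest number on one path in such a window. Both are nonincreasing in $j$, and all nonempty classes have size $\approx I_j$ or $\approx\ell_j$, respectively. From now on we ignore windows without marks.

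Put $D=I_h$. The system $R$ in any level-$j$ window satisfies
$$\frac{|R|}{n_R}\approx D,\qquad\frac{|R|}{p_R}\approx\ell_j,\qquad\frac{|R|^3}{n_R^2p_R^2}\approx\Delta_j:=\frac{\ell_j^2D^2}{I_j}.$$
Density gives $D,\ell_0\gtrsim n^\varepsilon$ and $\Delta_0\gtrsim n^{3\varepsilon}$. We choose three levels.

- Let $j_2<h$ be the last level with $\ell_j\ge n^{\varepsilon/10}$. No window up to this level is a singleton.
- Let $j_0\le j_2$ maximize $\Delta_jI_j^{-\varepsilon/2}$. Write $L=\ell_{j_0}$ and $w_j=I_{j_0}/I_j$.
- Let $j_1$ be the last level in $[j_0,j_2]$ with $w_j\le M^{6/\varepsilon}$.

Fix one window of level $j_0$, and let $R$ be its system. We work inside this window, which contains $\approx w_j$ windows of level $j$.

Since $I_0\le n^2$, we have $\Delta_{j_0}\gtrsim n^{2\varepsilon}$. Observation 2.1 gives $L\gtrsim\Delta_{j_0}$. Hence
$$|R|\gtrsim n^{2\varepsilon/3}\max\{n_R,\ p_R,\ (n_Rp_R)^{2/3}\}.\tag{10}$$
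The choices of $j_0$ and $j_1$ also give
$$w_j\,\ell_j^2/L^2=\Delta_j/\Delta_{j_0}\le w_j^{-\varepsilon/2}\le M^{-3}\qquad(j_1<j\le j_2).\tag{11}$$

Call a subsystem of $R$ *$j$-ordered* if it is ordered on the level-$j$ windows. Suppose it is also aligned inside each of them. Then Property 3 gives a $(j+1)$-ordered subsystem with at least half of the marks.

**Lemma 5.3.** *There is a $(j_1+1)$-ordered $T_0\subseteq R$ on at most $q$ paths, where $q\gtrsim p_R/M^{6/\varepsilon+1}$ and $|T_0|\gtrsim qL$.*

*Proof.* On each path $P$, choose a mark $v_P$ minimizing $\lambda_{j_1}$. Keep either the marks from $v_P$ onward or the marks up to $v_P$, whichever are more numerous.

The level-$j_1$ windows have $\lesssim M^{6/\varepsilon+1}$ hubs in total. Keep the $q$ paths with the most popular combination of a side and a hub $c$ of $v_P$.

Suppose the later marks were kept. For a kept mark $(P,v)$ and $j_0\le j\le j_1$, the number $x_P(v)-x_P(v_P)=\mathrm{dist}(v_P,v)$ is within $5\lambda_{j_1}(v_P)\le5\lambda_j(v)$ of $\mathrm{dist}(c,v)$. The function $\mathrm{dist}(c,\cdot)$ varies by less than $\lambda_j(v)$ on the level-$(j+1)$ window of $v$. So the system is aligned in every level-$j$ window. If the earlier marks were kept, use $-\mathrm{dist}(\cdot,c)$ instead.

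The system is trivially $j_0$-ordered. Apply Property 3 at levels $j_0,\dots,j_1$. ∎

### 5.3 Local-to-Global Alignment Lemma

**Lemma 5.4.** *Let $j_1<j\le j_2$, and let $T\subseteq T_0$ be $j$-ordered with $|T|\ge qL/M^{1/4}$. Then $T$ has a subsystem of size $\gtrsim n^{-2/t}|T|$ that is aligned in every level-$j$ window.*

*Proof.* Here windows have level $j$, and parts, scales and hubs come from splitting them.

A *group* consists of the marks of $T$ with a given window and hub. A *contact* is a switch within a group, and its scale is the larger of the scales of its two marks. The nodes of a contact of scale $\lambda$ are at roundtrip distance at most $10\lambda$.

Take two contacts from $P$ to $Q$ in different windows, with costs $c,c'$ and scales $\lambda,\lambda'$. Apply Lemma 2.2 to the earlier contact followed by the reverse of the later one. Apply it again with both switches reversed. We obtain
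$$|c-c'|\le10(\lambda+\lambda').\tag{12}$$

**Most contacts recur.** Place the windows, in order, at leaves of a complete binary tree of depth $\lceil\log n\rceil$. A contact in a window $A$ is *supported at depth $a$* if the same two paths have a contact of no greater scale below the sibling of the depth-$a$ ancestor of $A$. It is *good* if it is supported at $4t$ or more depths, and *bad* otherwise.

Fix two paths. At each tree node with a contact between them below it, prefer a child containing such a contact of least scale. Whenever the route from the root to $A$ takes a non-preferred child, all their contacts in $A$ gain a supported depth.

The depths at which this happens determine $A$. So only $O(\log^{4t}n)$ windows contain a bad contact between these two paths. In total there are $\lesssim q^2\ell_j^2$ bad contacts.

There are $\lesssim w_jM$ groups. Discard those below half of the average size, and choose a uniformly random mark in each other group as its *anchor*. In expectation, at least $|T|/4$ marks have scale no smaller than that of their anchor. By (11), the expected number of marks whose contact with the anchor is bad is
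$$\lesssim\ q^2\ell_j^2\cdot\frac{w_jM}{|T|}\ \le\ \frac{|T|}{M^{3/2}}.$$

So for some choice of anchors, $|T|/5$ marks have a good contact with an anchor of no greater scale. By pigeonhole, there is a subsystem $T'$ of these marks, with $|T'|\gtrsim|T|$, whose anchor contacts are all supported at the same $4t$ depths.

**Claim 5.5.** *Consider at most $2t$ switches of $T'$ in one window, each within a single part, that lead from path to path and back to the first. Their total cost has absolute value at most $120t\lambda$, where $\lambda$ is the largest scale of these parts.*

*Proof.* Route each switch through the anchor of its group. This gives at most $4t$ contacts of scale at most $\lambda$, with the same total cost.

The $4t$ common depths determine $4t$ disjoint intervals of windows. Replace the $i$-th contact by a supporting contact in the $i$-th interval from the left. By (12), each cost changes by at most $20\lambda$.

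The new contacts lie in strictly increasing windows, so Lemma 2.2 applies to them. The original cost is therefore at least $-4t\cdot30\lambda$. Reversing the original sequence gives the upper bound. ∎

**Constructing the alignment.** Work in one window. Sort the $m$ marks of a path in $T'$ by scale. For $1\le i\le t$, let its *band $i$* consist of the ranks from $\lfloor(i-1)m/t\rfloor+1$ to $\lceil im/t\rceil$. Each band has at least $m/t$ marks, and no scale in a band exceeds a scale in a later band.

Choose a root path, set its $\gamma$ to 0, and let $X_0$ contain only this path. Form $X_i$ from $X_{i-1}$ by adding each new path $Q$ that has a band-$i$ mark $(Q,v)$ in the same part as a band-$i$ mark $(P,u)$ with $P\in X_{i-1}$. Record one such switch for $Q$, and set
$$\gamma(Q)=\gamma(P)+x_P(u)-x_Q(v).$$

For some $i\le t$, the paths of $X_i$ have at most $n^{2/t}$ times as many marks as those of $X_{i-1}$. Select the band-$i$ marks of $X_{i-1}$, remove all paths of $X_i$, and repeat with the remaining paths.

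Finally, keep only the selections with the value of $i$ that accounts for the most marks. At least an $n^{-2/t}/t^2$ fraction of the marks survives. Different surviving selections use different parts, because each removed all remaining paths with a band-$i$ mark in its parts.

Let $(P,u)$ and $(Q,v)$ be surviving marks in a part $Y$. Follow the recorded switches from the root to $P$, switch to $Q$ in $Y$, and return to the root along reversed recorded switches. This takes at most $2t$ switches. By the ordering of the bands, all lie in parts of scale at most $\lambda(Y)$. Claim 5.5 gives
$$|\gamma(P)+x_P(u)-\gamma(Q)-x_Q(v)|\le120t\,\lambda(Y)\le\lambda(Y)\log n .$$
So we may take $g(Y)=\gamma(P)+x_P(u)$ for any surviving mark $(P,u)$ in $Y$. ∎

### 5.4 Proof of Lemma 2.4

Start from the system $T_0$ of Lemma 5.3. For $j=j_1+1,\dots,j_2$, apply Lemma 5.4 and then Property 3 of Lemma 5.2. The total loss is a factor $\lesssim n^{2h/t}=M^{1/5}$, so the size hypothesis of Lemma 5.4 holds throughout. We obtain a $(j_2+1)$-ordered system with at least $qL/M^{1/4}$ marks.

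Keep one mark of each path in each level-$(j_2+1)$ window that it uses. This loses a factor of at most $\ell_{j_2+1}<n^{\varepsilon/10}$. The result is acyclic, since we can list the nodes window by window. Its size is
$$\gtrsim\ \frac{|R|}{M^{6/\varepsilon+5/4}\,n^{\varepsilon/10}}\ \ge\ \frac{|R|}{n^{\varepsilon/5}}.$$
By (10), it is $(\varepsilon/3)$-dense. This proves Lemma 2.4, and with it Theorem 1.2. ∎
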